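\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\itg}{\mathbb{Z}}
\newcommand{\prj}{\mathbb{P}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fG}{\mathfrak{G}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{Failure of the Yau--Tian--Donaldson conjecture\\ for real test configurations and arcs}
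\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth polarised fivefold with finite automorphism group and no extremal K\"ahler metric, all of whose nontrivial one-parameter degenerations have positive Donaldson--Futaki invariant. The degenerations may be polarised by real classes and need not carry a $\cx^*$-action. The K-energy of this manifold is coercive on every space of Bergman metrics, but is unbounded below on the K\"ahler class. Thus the Yau--Tian--Donaldson conjecture is false for real and K\"ahler test configurations and for arcs, and CM-stability does not imply the existence of a canonical metric. We also give toric counterexamples in every dimension $n\ge4$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Finite dimensional tests for extremal metrics}

Let $(Y,L)$ be a polarised manifold, and let $\mathcal{B}_k$ be the space of Bergman metrics in $c_1(L)$, obtained from hermitian forms on $H^0(Y,L^k)$. Donaldson \cite{don01} proved that a constant scalar curvature K\"ahler (cscK) metric is a limit of balanced metrics in $\mathcal{B}_k$ when $\Aut(Y,L)$ is finite. Hashimoto \cite{has} extended this to extremal metrics by means of the equation $\bar\partial\,\mathrm{grad}^{1,0}\rho_k=0$ for the Bergman function. Such theorems derive finite dimensional stability from a canonical metric. The Yau--Tian--Donaldson (YTD) conjecture \cite{tian97,don02} asks for a converse.

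A converse holds if stability is assumed to be \emph{uniform} over all exponents $k$. This is due to Trusiani \cite{tru}, following Chen--Cheng \cite{cc}, Li \cite{li}, Boucksom--Jonsson \cite{bj} and Darvas--Zhang \cite{dz}. The original conjecture only requires each degeneration to have positive Donaldson--Futaki invariant. Liu \cite{liu}, developing a mechanism from \cite{acgt}, has given a counterexample to it. His manifold is destabilised by a deformation to the normal cone, which the definition misses because its parameter is irrational. This leaves open whether the conjecture only needs a larger class of degenerations. Three stronger conditions have been proposed.

\begin{description}
\item[A] \emph{Real polarisations.} Dervan--Ross \cite{dr} and Sj\"ostr\"om Dyrefelt \cite{sd} formulated the conjecture with test configurations polarised by K\"ahler classes. These detect the examples of \cite{acgt}, as Dervan \cite{der} showed. Tian--Zhang \cite{tz} showed that they detect Liu's example, and proposed admitting real polarisations for this reason.
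\item[B] \emph{Arcs.} Donaldson \cite{don12} and Wang \cite{wang} considered degenerations with no $\cx^*$-action; see also Dervan--Reboulet \cite{dre}.
\item[C] \emph{CM-stability.} Tian's programme \cite{tian97,tian00} aims to deduce existence from the properness of the K-energy on $\mathcal{B}_k$ for large $k$.
\end{description}

\begin{problem}\label{prob}
Does stability in the sense of \textbf{A}, \textbf{B} or \textbf{C} imply the existence of a cscK metric?
\end{problem}

\subsection{Statement of the results}

The answer is negative, even if all three are assumed. We work with \emph{real models} (Definition \ref{defmodel}). These are degenerations of $Y$ over a curve, polarised by a relatively nef real divisor, and they include all the degenerations in \textbf{A} and \textbf{B}. We write $\mathcal{M}$ for the K-energy and $J$ for Aubin's functional.

\begin{theorem}\label{main}
There exists a smooth polarised fivefold $(Y,L)$ with $\Aut(Y,L)$ finite and with the following properties.
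\begin{enumerate}
\item Every nontrivial real model of $(Y,L)$ has positive Donaldson--Futaki invariant.
\item Whenever $L^k$ is very ample, there are $\delta_k,C_k>0$ such that $\mathcal{M}\ge\delta_kJ-C_k$ on $\mathcal{B}_k$.
\item $\mathcal{M}$ is unbounded below on $c_1(L)$, and this class contains no extremal metric.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{maintoric}
For every $n\ge4$ there exists a smooth polarised toric $n$-fold which is polystable for real models, has K-energy unbounded below, and admits no extremal metric.
\end{theorem}

Both follow from two results on Donaldson's functional $\cF_P$ of a Delzant polytope $P$, recalled in \S\ref{sectoric}. We call a convex function \emph{locally piecewise affine} if it is a maximum of finitely many affine functions on each compact subset of the interior of its domain. Consider the following condition.
\begin{quote}
$(\ast)$\quad Every continuous convex function $f$ on $P$ has $\cF_P(f)\ge0$. If $\cF_P(f)=0$ and $f$ is locally piecewise affine, then $f$ is affine.
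\end{quote}

\begin{theorem}\label{thmpoly}
There exist a Delzant lattice polytope $P\subset\rl^4$ satisfying $(\ast)$ and a convex Lipschitz function $F_0$ on $\rl^4$ such that:
\begin{enumerate}
\item $\cF_P(F_0)=0$, and $F_0$ is smooth with nonzero Hessian on some open subset of $P$;
\item $P$ and $F_0$ are invariant under an element of $GL(4,\itg)$ of order four which fixes no nonzero vector;
\item the connected automorphism group of the toric manifold of $P$ is the torus.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmrigid}
Let $(X,L_X)$ be a polarised toric manifold whose polytope satisfies $(\ast)$, and let $(E,\Theta)$ be a point or a polarised elliptic curve. Then $(X\times E,L_X\boxtimes\Theta)$ is polystable for real models.
\end{theorem}

\subsection{Comparison to previously known results}

The obstruction in \cite{acgt,liu} is a crease at an irrational position. Ours is a crease along a strictly convex curve, which no change of coefficients can make algebraic. Liu's manifold has a $\cx^*$-action, and its K-energy is bounded below \cite{tz}. The case of finite automorphism group is raised in \cite{liu} and \cite{tz}. The latter mentions an unverified candidate for ordinary K-stability which, like our example, is a finite quotient.

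Tian--Zhang \cite{tz} also construct a K-semistable toric surface whose K-energy tends to $-\infty$ logarithmically along a ray. Lemma \ref{lemunbdd} uses the same mechanism. Their surface is not polystable for real test configurations, because on toric surfaces that condition implies existence \cite{don02,don09}. Decompositions of semistable polytopes were studied in \cite{don02,sze08}.

Theorem \ref{thmrigid} assumes no equivariance. Passing to a torus invariant filtration is an idea of Codogni--Stoppa \cite{cs}, also used in \cite{liu}. The concave transform comes from \cite{bc,wn}, and was applied to K-stability in \cite{sze15}. The main additional point here is that, if the Donaldson--Futaki invariant vanishes, the concave transform has \emph{integral gradient}, even for an irrational polarisation.

\subsection{Organisation of the paper}

Definitions are given in \S\ref{secbg}. In \S\ref{secplane} we describe signed measures on the plane which are nonnegative on convex functions once six moments vanish, and for which equality forces a curved crease. In \S\ref{secreal} we realise such a measure by a Delzant polytope, first approximately and then exactly. This proves Theorem \ref{thmpoly}. In \S\ref{secrigid} we prove Theorem \ref{thmrigid} and deduce the main results. We compare them with the recent existence theorems in \S\ref{secrel}. Two elementary lemmas on polytopes are proved in the appendix.

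\begin{notation}
We write $m=\dim Y$, $R_k=H^0(Y,L^k)$, $R=\bigoplus_kR_k$, $N_k=\dim R_k$, and $A=-mK_Y\cdot L^{m-1}/L^m$.
\end{notation}

\section{Background}\label{secbg}

\subsection{Real models and their norms}

Let $C$ be a smooth projective curve and $\tau$ a local parameter at a point $0\in C$.

\begin{definition}\label{defmodel}
A \textbf{real model} $(\cY,\cL)$ of $(Y,L)$ consists of
\begin{enumerate}
\item a smooth projective variety $\cY$ with a birational morphism $\pi:\cY\to Y\times C$ which is an isomorphism over $C\setminus\{0\}$;
\item a real divisor $\cL=\pi^*L+D$, nef over $C$, with $D$ supported on the central fibre $\cY_0$.
\end{enumerate}
Its Donaldson--Futaki invariant is
\[
\DF(\cY,\cL)=\frac1{m!}\Big(K_{\cY/C}\cdot\cL^m+\frac{A}{m+1}\cL^{m+1}\Big).
\]
\end{definition}

Adding a multiple of $\cY_0$ to $D$ does not change $\DF$, and $\cL$ is nef once $D\ge0$. Every normal test configuration or arc, with a rational or real polarisation, gives a real model with the same invariant after resolution. So does every K\"ahler test configuration for $(Y,c_1(L))$. Indeed, it is dominated by a blow-up of $Y\times\prj^1$, on which its class has the form $\pi^*c_1(L)+[D]$ by \cite[\S3]{sd}.

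Put $\cR_k=R_k\otimes\cx((\tau))$ and $\cR=\bigoplus\cR_k$, and let $o(s)$ be the order in $\tau$ of $s\in\cR_k$. Write $\cY_0=\sum b_i\mathcal{E}_i$, $D=\sum b_ic_i\mathcal{E}_i$ and $v_i=b_i^{-1}\mathrm{ord}_{\mathcal{E}_i}$. The \textbf{norm} of the model, in additive notation, is
\[
\chi=\min_i\chi_i,\qquad \chi_i(s)=v_i(s)+kc_i\quad(s\in\cR_k).
\]
Each $\chi_i$ is additive on products. By Izumi's inequality there is a constant $C_0$ with
\begin{equation}\label{izumi}
o\le v_i\le o+C_0k\quad\text{on }\cR_k .
\end{equation}
A nef and big divisor has no asymptotic base components, so $c_i=\sup_{k,s}(\chi(s)-v_i(s))/k$. Hence the norm determines $\cL$, up to pullback to a higher model.

\begin{definition}
A real model is \textbf{trivial} if $\chi=o+kc$ for some $c\in\rl$, or equivalently $D=c\cY_0$. It is a \textbf{product} if, after replacing $L$ by a power, $\chi=o\circ\gamma+kc$ for a graded $\cx((\tau))$-algebra automorphism $\gamma$ of $\cR$. We call $(Y,L)$ \textbf{polystable for real models} if $\DF\ge0$ for all of them, with equality only for products.
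\end{definition}

A normal ample test configuration which is a product in this sense has central fibre $(Y,L)$. Thus polystability for real models implies K-polystability.

\subsection{Toric manifolds}\label{sectoric}

Let $P\subset\rl^n$ be a Delzant polytope and $d\sigma$ the lattice measure on its facets. For the associated toric manifold we have $A=\sigma(\partial P)/\mathrm{vol}(P)$. Following \cite{don02}, set
\[
\cF_P(f)=\int_{\partial P}f\,d\sigma-A\int_Pf\,dx .
\]
Invariant K\"ahler metrics are described by symplectic potentials $U$ on $P$, and adding a smooth convex function on $\rl^n$ to such a potential gives another. Up to a positive factor and an additive constant, we have \cite[\S3.2]{don02}
\begin{equation}\label{kenergy}
\mathcal{M}(U)=-\int_P\log\det D^2U\,dx+\cF_P(U).
\end{equation}

\begin{lemma}\label{lemunbdd}
Let $F_0$ be a convex Lipschitz function on $\rl^n$ with $\cF_P(F_0)=0$, which is smooth with nonzero Hessian on an open subset of $P$. Then $\mathcal{M}$ is unbounded below. This remains true among metrics invariant under a finite group of lattice symmetries of $(P,F_0)$.
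\end{lemma}

\begin{proof}
Take an invariant potential $U$, and mollify $F_0$ at scale $1/p$ with an invariant kernel to obtain $F_p$. Then $p\cF_P(F_p)=O(1)$. We have $\det D^2(U+pF_p)\ge\det D^2U$ everywhere. On a fixed ball the ratio of these determinants is at least $cp$, for some $c>0$ and all large $p$. So $\mathcal{M}(U+pF_p)\to-\infty$ by (\ref{kenergy}).
\end{proof}

\section{Construction of measures with a curved crease}\label{secplane}

\subsection{Preliminaries}

Write $x=(t,y)\in\rl^2$, let $\fG=\{\pm1\}^2$ act by sign changes, and put $\Diamond_a=\{|t|+|y|\le a\}$. Define
\[
h_0(\xi)=-1+2(\xi-1)_+-\tfrac94(\xi-2)_++\tfrac14(\xi-4)_+,\qquad w_c(t,y)=h_0(|t|+|y|).
\]
Thus $h_0=-1$ on $[0,1]$, $h_0(2)=1$, $h_0'=-1/4$ on $(2,4)$, and $h_0=1/2$ on $[4,\infty)$. Let
\[
\Pi=\{t\ge0,\ \tfrac14\le y\le\tfrac34,\ t+y\le5\}.
\]
Throughout, $\theta>0$ is sufficiently small. We consider continuous $\fG$-invariant functions $w$ with $|w-w_c|\le\theta$ on $\Diamond_5$ which satisfy the following condition.
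\begin{quote}
(H)\quad On $\Pi$ we have $w=h(t+y)$, where $h$ is constant on $[\frac14,\frac78]$, and is a polynomial with $|h'+\frac14|\le\theta$ on $[2.1,2.9]$.
\end{quote}
Set
\begin{equation}\label{defpsi}
W(t,y)=\int_0^tw(t',y)\,dt',\qquad \psi(\xi)=\frac78+\frac1{h(7/8)}\int_{7/8}^\xi h .
\end{equation}
On $\Pi$ we have $W=h(7/8)\,(\psi(t+y)-y)$. On $[2.1,2.9]$ the polynomial $\psi$ is $C^2$-close to $1-(\xi-2)+(\xi-2)^2/8$. It is therefore decreasing and strictly convex, and its range contains $[\frac14,\frac34]$. Hence
\[
\rho(y)=\psi^{-1}(y)-y\quad(\tfrac14\le y\le\tfrac34)
\]
satisfies $-3<\rho'<-2$ and $\rho''>0$. For these $y$, the function $W(\cdot,y)$ is negative on $(0,\rho(y))$, vanishes at $\rho(y)$, and then increases. To see this, note that $w<0$ for $t+y\le1$, that $W\le-\frac14+2\theta$ for $1\le t+y\le2$, and that $w>0$ for $t+y\ge2$.

Put $y_1=\psi(2.6)$ and $y_2=\psi(2.4)$. For $w=w_c$ we have $y_1=0.445$, $\rho(y_1)=2.155$, $y_2=0.62$ and $\rho(y_2)=1.78$. Given an integer $\kappa\ge20$, define
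\[
r(y)=\begin{cases}\rho(y_1)+\kappa(y_1-y)&0\le y\le y_1,\\ \rho(y)&y_1\le y\le y_2,\\ \rho(y_2)+\kappa(y-y_2)&y\ge y_2.\end{cases}
\]
Then $r\ge\rho$ on $[\frac14,\frac34]$, and $r\ge4$ elsewhere. The function $r(y)+\kappa y$ is convex and nondecreasing, so
\begin{equation}\label{deff0}
f_0(t,y)=\max\{|t|,r(|y|)\}+\kappa|y|
\end{equation}
is convex and Lipschitz. The plane is tiled by the $\fG$-images of the three convex cells
\[
\Omega_1=\{|y|\le y_1,\ 0\le t\le r(|y|)\},\quad
\Omega_2=\{y\ge0,\ t\ge r(y)\},\quad
\Omega_3=\{y\ge y_2,\ |t|\le r(y)\}
\]
and of the strip $\Sigma=\{y_1\le y\le y_2,\ |t|\le\rho(y)\}$. The function $f_0$ is constant on $\Omega_1$, affine on $\Omega_2$, and an affine function of $y$ on $\Omega_3$. On $\Sigma$ it is a strictly convex function of $y$.

We next cancel the negative part of $w$ along horizontal segments. For $(t,y)\in\Diamond_5$ with $t\ge0$, put
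\[
Q(t,y)=\max_{0\le t'\le t}W(t',y)-W(t,y),\qquad \tilde w=w+\partial_tQ .
\]
Both are nonnegative. Since $\int_\xi^4h_0\ge1/2$ for $0\le\xi\le2$, and $h_0\ge1/2$ on $[2,5]$, the function $Q$ vanishes outside $\Diamond_4$. We extend $Q$ and $\tilde w$ evenly in $t$, and set $Q=0$ and $\tilde w=w$ outside $\Diamond_5$.

By the description of $W$ above, $Q=0$ wherever $|t|\ge r(|y|)$. Almost everywhere on $\Sigma$ we have $\tilde w=0$ and $Q>0$. For convex $f$ that is even in $t$, integration by parts gives
\begin{equation}\label{parts}
\int f\,(w-\tilde w)\,dx=\int Q\,|\partial_tf|\,dx\ \ge0 .
\end{equation}

We now fix some data, using the cells and the function $\tilde w_c$ attached to $w_c$. Recall that $\tilde w_c=1/2$ outside $\Diamond_4$.
\begin{enumerate}
\item Choose $\kappa$ so large that $p_1=(10,0)$ is interior to $\Omega_1$ and $\int_{\Omega_1}(t-10)\tilde w_c\,dx>0$.
\item Choose an integer $a>r(5)+6$, and put $\Delta_0=\Diamond_a$. Take $a$ so large that the barycentres $p_2,p_3$ of $\tilde w_c\,dx$ on $\Omega_2\cap\Delta_0$ and $\Omega_3\cap\Delta_0$ have norm at least $10$. Note that $\Omega_1$ lies in the interior of $\Delta_0$.
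\item Choose closed discs $O_j$ centred at $p_j$, of radius less than $1$, in the interior of $\Omega_j\cap\Delta_0$.
\item Choose smooth functions $b_j\ge0$, radial about $p_j$ and supported in $O_j$, with $\int b_j=\int_{\Omega_j\cap\Delta_0}\tilde w_c$ and
\begin{equation}\label{bump}
\int fb_j\,dx\le\frac18\int_{O_j}f\,dx\quad\text{for all convex $f\ge0$ with $f(p_j)=0$.}
\end{equation}
\end{enumerate}
Inequality (\ref{bump}) holds once the support of $b_j$ is small enough, since such $f$ satisfy $f(x)\le\mathrm{const}\,|x-p_j|\int_{O_j}f$ on the disc of half the radius. Let $b$ be the $\fG$-invariant function equal to $b_j$ on $\Omega_j$ and to zero on $\Sigma$. Our target density is $w_0=w_c-b$.

\subsection{Positivity and the case of equality}

\begin{definition}
Let $\Delta$ be a $\fG$-invariant convex polygon within Hausdorff distance $\theta$ of $\Delta_0$. A $\fG$-invariant measure $\mu=w\,dx+\beta$ on $\Delta$ is \textbf{$\theta$-admissible} if
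\begin{enumerate}
\item $w$ is continuous, satisfies (H), and $|w-w_0|\le\theta$;
\item $\beta$ is a nonnegative atomless measure on $\partial\Delta$ of mass at most $\theta$.
\end{enumerate}
Using the cells attached to $w$, we define its vector of moments
\[
\mathbf{m}(\mu)=\Big(\int_{\Omega_1}d\mu,\ \int_{\Omega_2}d\mu,\ \int_{\Omega_2}t\,d\mu,\ \int_{\Omega_2}y\,d\mu,\ \int_{\Omega_3}d\mu,\ \int_{\Omega_3}y\,d\mu\Big)\in\rl^6 .
\]
\end{definition}

Let $\tilde\mu=\tilde w\,dx+\beta$. It has the same six moments as $\mu$, because $Q$ vanishes on $\Omega_2$ and at the ends of the horizontal chords of $\Omega_1$ and $\Omega_3$. By the choice of $b$, the measure $w_0\,dx$ on $\Delta_0$ therefore has $\mathbf{m}=0$. The cells depend continuously on $w$, so $\mathbf{m}(\mu)\to0$ uniformly as $\theta\to0$.

\begin{proposition}\label{propplane}
Let $\mu$ be $\theta$-admissible, with $\theta$ sufficiently small, and suppose that $\mathbf{m}(\mu)=0$. Then $\mu(1)=\mu(f_0)=0$, and $\mu(f)\ge0$ for every continuous convex function $f$ on $\Delta$. If $\mu(f)=0$ and $f$ is locally piecewise affine, then $f$ is affine.
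\end{proposition}

\begin{proof}
The integral of $w$ over each horizontal chord of $\Sigma$ is zero. Together with $\mathbf{m}(\mu)=0$ this gives $\mu(1)=\mu(f_0)=0$.

A convex function is affine if its $\fG$-average is. So for the other assertions we may assume that $f$ is $\fG$-invariant. Let $\ell_j$ be a supporting affine function of $f$ at $p_j$, invariant under the stabiliser of $p_j$. Then $\ell_3$ depends only on $y$, and $\ell_1$ is a nondecreasing function of $t$ alone.

We have $\int_{\Omega_j}\ell_j\,d\tilde\mu=0$ for $j=2,3$. The quantity
\[
\int_{\Omega_1}(t-10)\,d\tilde\mu=\int_{\Omega_1}\big((t-10)w-Q\big)\,dx
\]
is positive for $w=w_0$, and hence for small $\theta$. Since $\tilde\mu(\Omega_1)=0$, we get $\int_{\Omega_1}\ell_1\,d\tilde\mu\ge0$.

Now $\tilde w\ge0$ on $\Diamond_4$, while $\tilde w\ge\frac14-b$ outside $\Diamond_4$ and on all of $\Omega_2$. Put $\Omega_2'=\Omega_2\cap\Delta$, and $\Omega_j'=(\Omega_j\cap\Delta)\setminus\Diamond_4$ for $j=1,3$. By (\ref{bump}),
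\[
\int_{\Omega_j}f\,d\tilde\mu\ \ge\ \int_{\Omega_j}(f-\ell_j)\,d\tilde\mu\ \ge\ \frac18\int_{\Omega_j'}(f-\ell_j)\,dx\ \ge0 .
\]
As $\tilde\mu=0$ on $\Sigma$, (\ref{parts}) gives $\mu(f)\ge0$. If equality holds, then $f=\ell_j$ on $\Omega_j'$, and $\partial_tf=0$ on $\Sigma$.

Suppose in addition that $f$ is locally piecewise affine. The strictly convex arc $\Sigma\cap\Omega_2$ is not contained in finitely many lines, so $f$ is affine near one of its points. Comparing the two sides of the arc gives $\partial_t\ell_2=0$. Thus $f\ge\ell_2$, with equality on $\Omega_2'$ and on its mirror image under $t\mapsto-t$. Equality then holds on their convex hull, which contains open subsets of $\Omega_1'$ and $\Omega_3'$. So $\ell_1=\ell_2=\ell_3$, and this function is a constant. Then $f$ is bounded below by this constant and equals it outside $\Diamond_4$. By convexity $f$ is constant.
\end{proof}

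\section{Reduction to a finite dimensional problem}\label{secreal}

We realise an admissible measure by a family of polygons over $\Delta$. The equation $\mathbf{m}(\mu)=0$ will become a linear system with rational coefficients.

\subsection{A family of polygons}

For a Delzant polygon $Z$, write $|Z|$ for its area and $|\partial Z|$ for its lattice perimeter. An edge $e$ has a lattice length $l_e$ and a self-intersection number $e^2$. Moving $e$ inwards by a small lattice distance $z$ has the effect
\begin{equation}\label{move}
l_e\mapsto l_e-e^2z,\qquad |\partial Z|\mapsto|\partial Z|-(2+e^2)z,\qquad |Z|\mapsto|Z|-l_ez+\tfrac12e^2z^2 .
\end{equation}
For disjoint edges these effects add.

Let $\mathfrak{D}$ be the symmetry group of the square $[-1,1]^2$. Cut off corners repeatedly and $\mathfrak{D}$-equivariantly until an open octant contains sixteen vertices. Cut off each of these vertices, and cut one of the new edges once more at an endpoint. We obtain a rational $\mathfrak{D}$-invariant Delzant polygon $Z$ with \emph{marked} edges
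\[
e_+,\quad e_-,\quad e_1,\dots,e_6,\quad e_1',\dots,e_8' ,
\]
whose $\mathfrak{D}$-images are pairwise disjoint. Here $e_+^2=-2$, and the other marked edges have self-intersection $-1$. We arrange that the lengths of the $e_j'$ are $\frac54l,\frac34l,l,\dots,l$ for some $l>0$.

Finally, shrink the whole modification towards the corners of the square, so that all new edges lie in $\{|\zeta_1|+|\zeta_2|>2-\delta\}$. This does not change the normals. In this section $A=|\partial Z|/|Z|$, which tends to $2$ as $\delta\to0$.

\begin{lemma}\label{lemfibre}
Let $\delta$ be sufficiently small, and let $Z'$ be a centrally symmetric polygon obtained by moving the marked edges of $Z$ and their images slightly. Then every continuous convex $f$ on $Z'$ satisfies
\[
\int_{\partial Z'}f\,d\sigma-A\int_{Z'}f\,d\zeta\ \ge\ \big(|\partial Z'|-A|Z'|\big)f(0),
\]
with equality only if $f$ is affine.
\end{lemma}

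\begin{proof}
By central symmetry we may subtract an affine function and assume $f\ge f(0)=0$. As in \cite{zz}, we decompose $Z'$ into cones from the origin. Since $f(\lambda\zeta)\le\lambda f(\zeta)$ for $0\le\lambda\le1$, the cones over the four long edges contribute at most $\frac13\int_{\partial Z'}f\,d\sigma$ to $\int_{Z'}f$.

The cone over the new edges near $(1,1)$ lies in $|\zeta_1-\zeta_2|\le\delta$. On each chord $\zeta_1+\zeta_2=\mathrm{const}$ of $Z'$, bound $f$ by the sum of its values at the endpoints. This shows that the cone contributes at most $c\delta\int_{\partial Z'}f\,d\sigma$, where $c$ is the largest $\ell^1$-norm of a primitive normal. The other corners are the same. It remains to take $\delta$ so small that $A(\frac13+4c\delta)<1$.
\end{proof}

Fix $Z$ as in the lemma, with $Al_e<1$ for all marked edges. The rational number
\[
\gamma_e=Al_e-2-e^2
\]
is then positive for $e=e_+$ and negative for the other marked edges. Fix a surjection $\mathfrak{D}\to\fG$, $g\mapsto\bar g$, with kernel $\{\pm1\}$, which sends the quarter turn to $-\mathrm{id}$. For a function $\phi$ on $\rl^2$ put $\langle\phi\rangle=\sum_{g\in\fG}\phi\circ g$.

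Suppose that we are given the following data:
\begin{enumerate}
\item a rational $\fG$-invariant Delzant polygon $\Delta$, an integer $q\ge1$, and a small rational $\epsilon>0$;
\item for each $e\in\{e_\pm,e_1,\dots,e_6\}$, a rational convex piecewise affine function $\phi_e$ such that $q\phi_e$ has integral gradients and its epigraph over $\Delta$ is Delzant.
\end{enumerate}
For $x\in\Delta$, let $Z_x$ be obtained from $Z$ by moving the edge $g(e)$ inwards by $\epsilon\phi_e(\bar gx)$, for all these $e$ and all $g\in\mathfrak{D}$. Each $Z_x$ is centrally symmetric. Define
\begin{equation}\label{defP}
P=\{(\epsilon x/q,\zeta):x\in\Delta,\ \zeta\in Z_x\}\subset\rl^4 .
\end{equation}
This is a rational convex polytope, invariant under $(\bar g,g)$ for all $g\in\mathfrak{D}$. At most one moving edge passes through any vertex of $Z_x$. So near each of its vertices, $P$ is lattice equivalent to the product of a half-line and one of the Delzant epigraphs. Hence $P$ is Delzant.

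By (\ref{move}) we have $|\partial Z_x|-A|Z_x|=2\epsilon w(x)$, where
\begin{equation}\label{defw}
w=\sum_e\Big\langle\gamma_e\phi_e-\frac{\epsilon A}2e^2\phi_e^2\Big\rangle,\qquad\text{and}\qquad
|Z_x|=|Z|-2\epsilon\sum_e\Big\langle l_e\phi_e-\frac\epsilon2e^2\phi_e^2\Big\rangle(x).
\end{equation}
Define a measure on $\Delta$ by
\begin{equation}\label{defmu}
\mu=w\,dx+\frac{q}{2\epsilon^2}\,|Z_x|\,d\sigma_{\partial\Delta}.
\end{equation}

\begin{lemma}\label{lemreduce}
If this $\mu$ satisfies the hypotheses of Proposition \ref{propplane}, then $P$ satisfies $(\ast)$, and the function $F_0(\epsilon x/q,\zeta)=f_0(x)$ has $\cF_P(F_0)=0$.
\end{lemma}

\begin{proof}
Consider a facet of $P$ that does not lie over $\partial\Delta$. The $\zeta$-component of its primitive normal is a primitive normal of $Z$. So its lattice measure is the product of Lebesgue measure on the base and the lattice measure on $\partial Z_x$.

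Let $F$ be continuous and convex on $P$, and put $f(x)=F(\epsilon x/q,0)$. Apply Lemma \ref{lemfibre} to every fibre, and Jensen's inequality to the fibres over $\partial\Delta$. This gives
\[
\int_{\partial P}F\,d\sigma-A\int_PF\ \ge\ \frac{2\epsilon^3}{q^2}\,\mu(f),
\]
with equality exactly when $F$ is affine on every fibre. Taking $F=1$ shows that $A=\sigma(\partial P)/\mathrm{vol}(P)$, so the left-hand side is $\cF_P(F)$. Hence $\cF_P(F)\ge0$ and $\cF_P(F_0)=0$.

If $\cF_P(F)=0$ and $F$ is locally piecewise affine, then $F$ is affine on every fibre and on $\{\zeta=0\}$. Subtract a supporting affine function at the origin. The result is nonnegative, so it vanishes on $\{\zeta=0\}$, and then on every fibre.
\end{proof}

\subsection{Approximate solutions}

Let $\mathcal{C}$ be the set of rational convex piecewise affine functions vanishing on $\{|x|\le7\}$. Any smooth $\varphi$ with compact support in $\{|x|>9\}$ is a uniform limit on $\Diamond_{a+1}$ of differences of elements of $\mathcal{C}$. Indeed, for large $c$ both $c(|x|^2-64)_+$ and $c(|x|^2-64)_++\varphi$ are convex and nonnegative. Each is approximated from below by the maximum of $0$ and finitely many rational affine functions.

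Compute moments for now with $\Delta_0$ and the cells of $w_c$. Invariant smooth densities supported in the $\fG$-images of the discs $O_j$ realise every vector of $\rl^6$. We may therefore fix $\phi_{e_1},\dots,\phi_{e_6}\in\mathcal{C}$ such that
\begin{equation}\label{basis}
\text{the moment vectors of }\langle\phi_{e_1}\rangle dx,\dots,\langle\phi_{e_6}\rangle dx\text{ form a basis of }\rl^6 .
\end{equation}
Given a small $\vartheta>0$, we make the remaining choices in the following order.

\begin{description}
\item[Step 1] Choose $\phi'_\pm\in\mathcal{C}$ such that $\phi'_+-\phi'_-$ is within $\vartheta$ of $-b-\sum_i\gamma_{e_i}\langle\phi_{e_i}\rangle$ on $\Diamond_{a+1}$. With $\xi=|t|+|y|$, put
\[
\phi_{e_+}=\frac{2(\xi-1)_++\frac14(\xi-4)_++\phi'_+}{4\gamma_{e_+}},\qquad
\phi_{e_-}=\frac{1+\frac94(\xi-2)_++\phi'_-}{4|\gamma_{e_-}|}.
\]
Then $\sum_e\gamma_e\langle\phi_e\rangle$ is within $\vartheta$ of $w_0$, and equals $w_c$ on $\Diamond_6$.

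\item[Step 2] Choose $q$ such that all the $q\phi_e$ have integral gradients. Choose a rational $\epsilon>0$ with $\epsilon(1+\phi_e^2)\le\vartheta$ on $\Diamond_{a+1}$ for all $e$.

\item[Step 3] Choose $\Delta$ within $\vartheta$ of $\Delta_0$, with $q|\partial\Delta|/\epsilon^2\le\vartheta$. To do so, take the rhombus $p|t|+(p+1)|y|\le pa$ for a large integer $p$. Its lattice perimeter is $4a/(p+1)$. Then resolve its corners equivariantly, using very short edges.

\item[Step 4] By Lemma \ref{lemdelzant}, replace each $\phi_e$ by a uniformly close rational convex piecewise affine function such that $q\phi_e$ has integral gradients and Delzant epigraph. Make the error less than $\vartheta$, and small enough for the next paragraph to apply.
\end{description}

Subdifferentials are upper semicontinuous under uniform convergence, and all gradients in Step 4 lie in the fixed lattice $q^{-1}\itg^2$. So a sufficiently close approximation retains the following properties.
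\begin{enumerate}
\item Each $\phi_{e_i}$ is constant on $\Diamond_5$. We subtract this constant.
\item On $\Pi$, each $\phi_{e_\pm}\circ g$ with $g\in\fG$ depends only on $t+y$. It is constant where $t+y\le\frac78$, and affine with unchanged gradient where $2.1\le t+y\le2.9$.
\end{enumerate}
It follows from (\ref{defw}) that the measure (\ref{defmu}) is $\theta$-admissible, with $\theta\to0$ as $\vartheta\to0$. In particular $\mathbf{m}(\mu)\to0$.

Moreover, $\mathbf{m}(\mu)$ is \emph{rational}. Indeed, $w$ and $|Z_x|$ are rational polynomials on the pieces of a rational polygonal subdivision of $\Delta$. By (\ref{defpsi}), $\psi$ is a rational polynomial on $[2.1,2.9]$. The cells are thus bounded by rational segments and by the polynomial arc
\[
\xi\mapsto(\xi-\psi(\xi),\psi(\xi)),\qquad 2.4\le\xi\le2.6 .
\]
Between this arc and its chord, $w$ is a single polynomial. So all six integrals are rational.

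\subsection{Exact solution and the proof of Theorem \ref{thmpoly}}

We keep $\Delta$, $q$, $\epsilon$ and the $\phi_e$, and perturb $Z$. Move $e_i$ and its $\mathfrak{D}$-images inwards by a small rational number $\eta_i$, so that $l_{e_i}$ increases by $\eta_i$.

We use the edges $e_j'$ to restore $|Z|$ and $|\partial Z|$. By (\ref{move}), it suffices to preserve the sum, and the sum of squares, of the lengths of the fourteen edges $e_i,e_j'$. Give the $e'_j$ the lengths $l'\pm z_1,\dots,l'\pm z_4$; initially $l'=l$ and $z=(l/4,0,0,0)$. The first condition determines a rational $l'$ near $l$. The second prescribes $\sum z_j^2$ to be a rational number near $l^2/16$. By Lagrange's four-square theorem this sphere has a rational point, so its rational points are dense. We may therefore take $z$ rational and near its initial value.

The perturbation changes neither $A$ nor $l_{e_\pm}$. By (\ref{defw}), it changes $\mu$ exactly to
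\[
\mu_\eta=\mu+\sum_{i=1}^6\eta_i\,\langle\phi_{e_i}\rangle\Big(A\,dx-\frac q\epsilon\,d\sigma_{\partial\Delta}\Big).
\]
The density on $\Diamond_5$ is unchanged, and hence so are the cells. Thus $\mathbf{m}(\mu_\eta)=0$ is a system of six linear equations in $\eta$ with rational coefficients. As $\vartheta\to0$, its constant term tends to zero and its matrix tends to an invertible one, by (\ref{basis}). It therefore has a rational solution $\eta$, and $\eta\to0$. For small $\vartheta$, Lemma \ref{lemreduce} applies to the perturbed polytope. We dilate it to a lattice polytope.

This proves $(\ast)$. Item 1 follows since $f_0=\rho(y)+\kappa y$ on $\Sigma$. For item 2, take $-\mathrm{id}$ on the first factor of $\rl^2\times\rl^2$ and the quarter turn on the second.

For item 3, recall that the connected automorphism group is generated by the torus and the root subgroups, and that a root pairs positively with exactly one outer normal of $P$ \cite{dem}. The normals of $\Delta$, and those of the non-moving edges of $Z$, are normals of $P$. Each of these two sets is centrally symmetric and contains at least three pairwise independent vectors. So every nonzero vector pairs positively with at least two normals, and there are no roots. \qed

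\section{Real models of toric manifolds}\label{secrigid}

Let $(Y,L)=(X\times E,L_X\boxtimes\Theta)$ be as in Theorem \ref{thmrigid}, with polytope $P\subset\rl^n$. The constant $A$ is the same for $X$ and $Y$. Fix a real model with norm $\chi$. Replacing $L$ by a power, we may assume that $P$ has a unimodular triangulation \cite{kkms}. Adding a multiple of $\cY_0$, we may assume that $D\ge2g_C\cY_0$, where $g_C$ is the genus of $C$.

\subsection{Lower bound for the Donaldson--Futaki invariant}

We have $R_k=\bigoplus R_{k,u}$, where $u$ runs over $kP\cap\itg^n$ and $R_{k,u}\cong H^0(E,\Theta^k)$. For $0\ne s\in\cR_k$, consider the coefficient of $\tau^{o(s)}$. Let $u(s)$ be the lexicographically least weight that occurs in it, and let $\lt(s)\in R_{k,u(s)}$ be the corresponding component. Then $o$ and $u$ are additive on products, and $\lt$ is multiplicative. The subspaces
\[
F^\lambda R_{k,u}=\{0\}\cup\{\lt(s):u(s)=u,\ \chi(s)-o(s)\ge\lambda\}
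\]
form a multiplicative filtration of $R$. It is linearly bounded by (\ref{izumi}), and $F^0R=R$. Let $\lambda_k(u,0)\ge\lambda_k(u,1)\ge\cdots$ be its jumping numbers on $R_{k,u}$.

Let $D_k$ be the integral divisor nearest to $kD$, and let $\epsilon_k$ be the largest absolute value of a coefficient of $D_k-kD$. By Dirichlet's theorem, $\epsilon_k\to0$ along an infinite set $\mathcal{K}\subset\mathbb{N}$. Put $M_k=k\pi^*L+D_k$. Its sections over $\cx[[\tau]]$ form a lattice $\Lambda_k\subset\cR_k$. The integer valued norm $\chi'$ with $\{\chi'\ge0\}=\Lambda_k$ satisfies
\[
\chi-1-\epsilon_k\le\chi'\le\chi+\epsilon_k .
\]
Define $F'$ and $\lambda'_k(u,j)\in\itg$ from $\chi'$ in the same way.

\begin{lemma}\label{lemrr}
As $k\to\infty$ in $\mathcal{K}$, we have
\[
\sum_{u,j}\lambda'_k(u,j)\ \ge\ \frac{\cL^{m+1}}{(m+1)!}k^{m+1}-\frac{K_{\cY/C}\cdot\cL^m}{2\,m!}k^m-o(k^m),
\]
and the two sides differ by $O(k^m)$.
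\end{lemma}

\begin{proof}
Filter $\Lambda_k$ by the lexicographic order of $(o,u)$. The graded piece at $(-i,u)$ is $F'^iR_{k,u}$. So the left-hand side is the length of $\Lambda_k/R_k[[\tau]]$, which is the degree of the direct image of $M_k$ on $C$. This direct image has no $H^1$, since $D_k\ge2g_C\cY_0$. The left-hand side therefore equals $h^0(M_k)-(1-g_C)N_k$.

Since $M_k$ differs from the nef divisor $k\cL$ by a bounded amount, we have $h^i(M_k)=O(k^{m+1-i})$. To see this, take a general very ample $H$ such that all the $M_k+H-K_\cY$ are ample. Kodaira vanishing gives $h^i(M_k)\le h^{i-1}((M_k+H)|_H)$ for $i\ge1$, and we induct on the dimension.

Thus $h^0(M_k)$ is within $O(k^m)$ of the Euler characteristic of $M_k$, and is at least that number minus $O(k^{m-1})$. The lemma follows from Riemann--Roch and $\epsilon_k\to0$.
\end{proof}

\begin{proposition}\label{propaffine}
We have $\DF(\cY,\cL)\ge0$. If equality holds, there is an affine function $g$ on $P$ with integral gradient such that $\lambda_k(u,j)\le kg(u/k)$ for all $k,u,j$, and
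\begin{equation}\label{mean}
\frac1{N_k}\sum_{u,j}\big|kg(u/k)-\lambda'_k(u,j)\big|\to0\qquad(k\in\mathcal{K}).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $E$ is a point, so that $j=0$. Let $g$ be the least upper semicontinuous concave function on $P$ with $kg(u/k)\ge\lambda_k(u,0)$ for all $k,u$. It is bounded, and it is continuous because $P$ is a polytope. By \cite{bc,wn}, $k^{-m-1}\sum\lambda_k\to\int_Pg$. Hence $\int_Pg=\cL^{m+1}/(m+1)!$.

Put $\delta_k(u,0)=kg(u/k)-\lambda'_k(u,0)\ge-\epsilon_k$. Lemmas \ref{lemrr} and \ref{lemem} give
\[
2k^{-m}\sum\delta_k\ \le\ \DF(\cY,\cL)-\cF_P(-g)+o(1).
\]
By $(\ast)$ we get $\DF\ge0$. If $\DF=0$, then $\cF_P(g)=0$ and (\ref{mean}) holds.

Now let $E$ be elliptic and $d=\deg\Theta$. At a very general point of $E$, each subspace $V=F^\lambda R_{k,u}$ has vanishing orders $0,1,\dots,\dim V-1$. The weight and the vanishing order at this point define a valuation with Okounkov body $P\times[0,d]$. Its concave transform is the least upper semicontinuous concave function $G$ with $kG(u/k,j/k)\ge\lambda_k(u,j)$. As before, $G$ is continuous and $\int G=\cL^{m+1}/(m+1)!$. By minimality, $G(x,z)\le G(x,0)$. We claim that
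\begin{equation}\label{shift}
\lambda_k(u,j)\le kG\big(u/k,(j+1)/k\big)\qquad\text{for }j\ge1 .
\end{equation}

Let $\lambda=\lambda_k(u,j)$ and $V=F^\lambda R_{k,u}$. Since $\dim V\ge j+1\ge2$, the space $V$ generates a line bundle $\mathcal{V}$ on $E$ with $j+1\le\deg\mathcal{V}\le kd$. The base point free pencil trick gives
\[
V^p\cdot H^0(\Theta^{k+1})=H^0(\mathcal{V}^p\otimes\Theta^{k+1}),
\]
and this space has dimension greater than $p(j+1)$. So $\lambda_{pk+k+1}(pu+u',p(j+1))\ge p\lambda$ for any fixed weight $u'$ of $R_{k+1}$. Letting $p\to\infty$ proves (\ref{shift}).

Write $j^+=j+1$ for $j\ge1$, and $0^+=0$. Put
\[
\delta_k(u,j)=kG(u/k,j^+/k)-\lambda'_k(u,j)\ge-\epsilon_k,\qquad \bar G(x)=\int_0^dG(x,z)\,dz .
\]
By concavity and the trapezium rule, uniformly in $x$,
\[
\sum_{j=0}^{kd-1}G(x,j^+/k)\le k\bar G(x)-\tfrac12\big(G(x,0)-G(x,d)\big)+o(1).
\]
Lemmas \ref{lemrr} and \ref{lemem} now give
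\[
2k^{-m}\sum\delta_k\le\DF(\cY,\cL)-\cF_P(-\bar G)-\int_P\big(G(x,0)-G(x,d)\big)dx+o(1).
\]
Again $\DF\ge0$. If $\DF=0$, then $G(x,z)=g(x)$ is independent of $z$, $\cF_P(g)=0$, and (\ref{mean}) holds.

It remains to show, in both cases, that $g$ is affine with integral gradient. By (\ref{mean}), the mean over $u$ of the distance from $kg(u/k)$ to $\itg$ tends to zero. The same then holds for $kg((u+\mathbf{e})/k)-kg(u/k)$, where $\mathbf{e}$ is a coordinate vector. With $u=\lfloor kx\rfloor$, this difference converges to $\partial_{\mathbf{e}}g(x)$ at every interior point where the concave function $g$ is differentiable. Fatou's lemma gives $\nabla g\in\itg^n$ almost everywhere.

On a compact subset of the interior the gradient is bounded, so it takes finitely many values there. Each value determines one supporting affine function. Thus $-g$ is locally piecewise affine, and it is affine by $(\ast)$.
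\end{proof}

\subsection{Models with vanishing invariant}

Assume from now on that $\DF(\cY,\cL)=0$. For $0\ne s\in\cR_k$ put
\[
\ell(s)=o(s)+kg(u(s)/k).
\]
This is additive on products, and $\chi\le\ell$ by Proposition \ref{propaffine}.

\begin{lemma}\label{lemval}
We have $\chi=\chi_i$ for a single index $i$.
\end{lemma}

\begin{proof}
Write $\chi=\min_{i\in I}\chi_i$ with $I$ minimal, and suppose that $1,2\in I$. For $i=1,2$, there is $s_i'\in\cR_{a_i}$ with $\chi_i(s'_i)<\chi_j(s'_i)$ for all $j\in I\setminus\{i\}$. Consider
\[
V_i=(s'_i)^p\,\cR_{k-a_ip}\subset\cR_k,
\]
with $k-a_ip$ approximately a small fixed fraction of $k$. By (\ref{izumi}), for large $k$ we have $\chi_j\ge\chi_i+1$ on $V_i$ for all $j\in I\setminus\{i\}$. Moreover $\dim V_i\ge cN_k$ for some $c>0$.

The image of $V_i\cap\Lambda_k$ in $\Lambda_k/\tau\Lambda_k$ has the same dimension as $V_i$. The filtration of $\Lambda_k/\tau\Lambda_k$ by $(o,u)$ has graded piece $F'^\lambda R_{k,u}/F'^{\lambda+1}R_{k,u}$ at $(-\lambda,u)$. By (\ref{mean}), the pieces with $kg(u/k)-\lambda\ge\frac14$ have total dimension $o(N_k)$. So for large $k\in\mathcal{K}$ there is a nonzero
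\[
s_i\in(V_i\cap\Lambda_k)+\tau\Lambda_k\quad\text{with}\quad\ell(s_i)<\tfrac14 .
\]
It satisfies $\chi_i(s_i)\ge-\epsilon_k$, and $\chi_j(s_i)\ge1-\epsilon_k$ for $j\in I\setminus\{i\}$. Therefore
\[
1-2\epsilon_k\le\chi(s_1s_2)\le\ell(s_1)+\ell(s_2)<\tfrac12,
\]
which is a contradiction.
\end{proof}

Subtract $kc_i$ from $\chi$ and $c_i$ from $g$. We may thus assume that $\chi=v_i=:v$, which takes values in $b_i^{-1}\itg$. The numbers $kg(u/k)-\lambda_k(u,j)$ are nonnegative, and their mean tends to zero along $\mathcal{K}$.

We claim that $\min_Pg=0$. Since $v\ge o$, we have $g\ge0$. Choose $s\in R_a$ with $v(s)=0$. On $s^p\cR_{k-ap}$ we have $v-o\le C_0(k-ap)$. By the minimax principle, at least $N_{k-ap}$ of the jumping numbers in degree $k$ are at most $C_0(k-ap)$. Taking $k-ap$ to be an arbitrarily small fixed fraction of $k$ proves the claim.

The minimum is attained at a vertex and $\nabla g$ is integral, so $kg(u/k)\in\itg$. Hence all but $o(N_k)$ of the numbers $kg(u/k)-\lambda_k(u,j)$ vanish. In other words, the subalgebra
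\[
B=\bigoplus_{k,u}F^{kg(u/k)}R_{k,u}\subset R
\]
has $\dim B_k/N_k\to1$ along $\mathcal{K}$. This ratio has a limit along the degrees in which $B_k\ne0$, by \cite{kk}. Replacing $L$ by a power, we may assume that $\dim B_k/N_k\to1$ as $k\to\infty$, and that $R$ is generated in degree one.

\begin{lemma}\label{lemfull}
If $B'\supset B$ is a graded domain with $\dim B'_k=N_k$ for all $k$, then $B'\cong R$.
\end{lemma}

\begin{proof}
Let $0\ne x\in B'_a$. For large $k$, a dimension count gives $xB_k\cap B_{k+a}\ne0$. So $B'$ embeds in the fraction field of $R$, and $x$ is a rational section of $L^a$.

Suppose that $x$ has a pole along a prime divisor. Since $L$ is ample, the sections in $R_{pa}$ which vanish to order at least $p$ along this divisor have codimension at least $cN_{pa}$, for some $c>0$. For any other section $s$ we have $x^ps\notin R$. Hence, for large $p$,
\[
\dim\big(B_{2pa}+x^pB_{pa}\big)\ge\dim B_{2pa}+(c-o(1))N_{pa}>N_{2pa},
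\]
which is impossible. So $B'\subset R$, and equality holds by dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrigid}]
It remains to show that $v$ is the norm of a product. Let $R'$ be the graded domain whose piece of degree $k$ is the subquotient $\{v\ge0\}/\{v>0\}$ of $\cR_k$.

For $0\ne x\in R'_k$, let $\nu(x)$ be the lexicographically largest value of $(k,o(s),u(s))$ over all lifts $s$ of $x$. Extend $\nu$ to $R'$ using the component of lowest degree, with $\nu(0)=\infty$. Then
\[
\nu(x+x')\ge\min\{\nu(x),\nu(x')\},\qquad\nu(xx')\ge\nu(x)+\nu(x').
\]

Call $s\in\cR_k$ \emph{sharp} if $v(s)=\ell(s)=0$. The leading terms of sharp sections are exactly the nonzero weight vectors of $B$. If $s$ is sharp and $v(s')>0$, then $\ell(s')>0$, so $(o,u)(s')\ne(o,u)(s)$. It follows that the class of $s$ has $\nu=(k,o(s),u(s))$, and that it determines $\lt(s)$.

Let $S\subset R'$ be the set of classes of sharp sections. It is closed under multiplication, and on it $\nu$ is additive and $\lt$ is multiplicative. Suppose that $x,x'\in S$ have the same $\nu$. If $\lt(x)+\lt(x')\ne0$, then $x+x'$ lies in $S$ and has this leading term. Otherwise $\nu(x+x')>\nu(x)$.

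In particular $\dim R'_k\ge\dim B_k$. In degree $k$, the dimensions of $\{v\ge\alpha\}/\{v>\alpha\}$, for $\alpha\in\rl/\itg$, add up to $N_k$. If $v$ took a non-integral value, then multiplying $R'$ by the corresponding section would give a second such piece of dimension $(1-o(1))N_k$. So $v$ is integer valued. Thus $R'$ is the reduction modulo $\tau$ of the algebra $\{v\ge0\}$, and $\dim R'_k=N_k$.

The fractions $x/x'$ with $x'\in S$ and $\nu(x)\ge\nu(x')$ form a subring of the fraction field of $R'$. Those with $\nu(x)>\nu(x')$ form a proper ideal. By Chevalley's extension theorem, there is a valuation $\varpi$ of this field which is nonnegative on the subring and positive on the ideal. For $x\in S$, send $\lt(x)$ to the class of $x$ in $\mathrm{gr}_\varpi R'=\bigoplus_k\mathrm{gr}_\varpi R'_k$. By the properties of $S$, this defines an injective homomorphism of graded algebras $B\to\mathrm{gr}_\varpi R'$. Lemma \ref{lemfull} gives
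\[
\mathrm{gr}_\varpi R'\cong R .
\]

Consequently $R'$, and hence $\{v\ge0\}$, is generated in degree one. Consider $Y$ and $Y'=\mathrm{Proj}\,R'$ as points of the Hilbert scheme of $\prj^{N_1-1}$. The algebra $\{v\ge0\}$ defines an arc $\gamma(\tau)\cdot Y$ with limit $Y'$, where $\gamma\in GL(N_1,\cx((\tau)))$. Conversely, in a basis of $R'_1$ adapted to $\varpi$, the initial ideal of $Y'$ defines a copy of $Y$. This involves only finitely many inequalities between weights, so it is the limit of $Y'$ under a one-parameter subgroup.

Each of the two orbits therefore lies in the closure of the other, and so they coincide. The orbit map is smooth, so the arc lifts to $GL(N_1,\cx[[\tau]])$. Thus $\gamma$ is the product of an element of that group and an automorphism of $\cR$. This means that the model is a product.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{main} and \ref{maintoric}}

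Let $P$ be as in Theorem \ref{thmpoly}, with toric manifold $(X,L_X)$ and torus $T$.

\begin{proof}[Proof of Theorem \ref{maintoric}]
For an interval $I$ we have
\[
\cF_{P\times I}(f)=\int_I\cF_P(f(\cdot,z))\,dz+\int_P\cF_I(f(x,\cdot))\,dx .
\]
Since $\cF_I$ is positive on non-affine convex functions, $(\ast)$ passes to $P\times I$, as in Lemma \ref{lemreduce}. So Theorem \ref{thmrigid} and Lemma \ref{lemunbdd} apply to $X\times(\prj^1)^{n-4}$. The Futaki invariant vanishes, so an extremal metric would be cscK. It would then minimise $\mathcal{M}$ by \cite{bb}, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma=\itg/4$ act on $X$ by the symmetry in Theorem \ref{thmpoly}, and on an elliptic curve $E$ by translation by a point of order four. Take $\Theta$ to be pulled back from $E/\Gamma$. The diagonal action is free, and we let $(Y,L)$ be the quotient of $(X\times E,L_X\boxtimes\Theta)$. The Lie algebra of $\Aut(Y,L)$ is $\mathrm{Lie}(T)^\Gamma=0$, so this group is finite.

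For item 3, take the $\Gamma$-invariant metrics of Lemma \ref{lemunbdd} and multiply by a flat metric on $E$. These descend to $Y$, and their K-energies tend to $-\infty$. As above, there is no extremal metric.

For item 1, pull a real model of $Y$ back along the \'etale cover. This multiplies $\DF$ by four, so $\DF\ge0$. If $\DF=0$, the pullback is a product. The group of graded automorphisms of the section ring of $X\times E$ has identity component $T\times\cx^*$. So the norm of the pullback is
\[
\sum_us_u\ \mapsto\ \min_u\big(o(s_u)+\langle\xi,u\rangle\big)+kc
\]
for some $\xi\in\itg^4$. It is $\Gamma$-invariant, so $\xi=0$ and the model is trivial.

For item 2, regard $\mathcal{M}$ and $J$ as functions on $SL(N_k,\cx)$. Up to a positive factor and a bounded error, each is a rational linear combination of functions $\log\|\gamma\cdot\mathbf{v}\|$, for vectors $\mathbf{v}$ in finite dimensional representations; see Paul \cite{paul} and \cite[\S5]{bhj}. So after rescaling we may write
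\[
\mathcal{M}=\log\Phi+O(1),\qquad J=\log\Psi+O(1),
\]
with $\Phi$ and $\Psi$ positive, continuous and semialgebraic. Put $\varphi(z)=\inf_{\Psi=z}\Phi$. Since $\mathcal{M}$ is bounded below where $J$ is bounded, it suffices to show that $\varphi(z)+1\ge z^\delta$ for some $\delta>0$ and all large $z$.

By semialgebraic choice, there is a semialgebraic path $\gamma(z)$ with $\Psi(\gamma(z))=z$ and $\Phi(\gamma(z))\le\varphi(z)+1$. For large $z$ its entries are algebraic Puiseux series. They are therefore meromorphic functions on a pointed curve $(C,0)$, with local parameter $\tau=z^{-1/p}$ for some $p$.

Resolve the rational map $Y\times C\dashrightarrow\prj^{N_k-1}$ given by $\gamma$ over the point $0$. We obtain a real model, in which $k\cL$ is the pullback of $\mathcal{O}(1)$ near $\cY_0$. After a base change we may assume that $\cY_0$ is reduced with simple normal crossings \cite{kkms}. If the model were trivial, the potentials of the metrics $\omega_\tau$ defined by $\gamma$ would have bounded oscillation. This contradicts $J\to\infty$. Hence $\DF(\cY,\cL)>0$ by item 1.

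Finally we use the standard slope estimate (cf.\ \cite[\S3]{bhj} and \cite{dre}), which we recall. A smooth metric on $K_{\cY/C}$ defines volume forms on the fibres, of total mass $O(|\log|\tau||^m)$. The Chen--Tian formula expresses $\mathcal{M}(\omega_\tau)$ as a sum of two terms. The first is the entropy of $\omega_\tau^m$ relative to these volume forms, which is at least $-O(\log|\log|\tau||)$ by Jensen's inequality. The second compares the induced metric on the Deligne pairing
\[
\langle K_{\cY/C},\cL^m\rangle+\tfrac A{m+1}\langle\cL^{m+1}\rangle
\]
with the constant metric from the trivial model. The induced metric is continuous at $0$, so this term is $c\,\DF(\cY,\cL)\log|\tau|^{-1}+O(1)$ with $c>0$. Thus $\log\Phi(\gamma(z))\ge\delta\log z$ for some $\delta>0$ and all large $z$, as required.
\end{proof}

\section{Relationship to recent related works}\label{secrel}

The existence theorems of \cite{li,bj,dz,tru} assume either a uniform lower bound for the stability invariant, or its positivity on a completion of the space of test configurations. Theorem \ref{main} shows that such a hypothesis cannot be replaced by positivity on all real models, nor by coercivity at each level of quantisation. The constants $\delta_k$ in Theorem \ref{main} cannot be bounded away from zero, since otherwise $(Y,L)$ would be uniformly K-stable. The obstruction is the filtration defined by $F_0$. It is visible to the completed theory of \cite{bj}, but it does not come from any real model.

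We do not decide whether our examples are asymptotically Chow polystable. If the quantised extremal equation of \cite{has} has solutions on them, no sequence of solutions with $k\to\infty$ can converge smoothly, since the limit would be extremal. We also leave open whether Theorem \ref{maintoric} holds for $n=3$. It fails for $n=2$ by \cite{don09}.

\appendix

\section{Some results on polytopes used in \S\ref{secreal} and \S\ref{secrigid}}

\begin{lemma}\label{lemdelzant}
Let $\Delta$ be a rational Delzant polygon, and let $\phi$ be a maximum of finitely many affine functions with integral gradients. Then $\phi$ is a uniform limit on $\Delta$ of functions of the same kind which have rational coefficients and Delzant epigraph over $\Delta$.
\end{lemma}

\begin{proof}
A generic small rational change of the constant terms makes the epigraph simple. Its inner normals have height (last coordinate) $1$ for the graph facets, and height $0$ for the vertical facets. We claim that a vertex cone which is not unimodular contains a lattice point of height $1$ whose coefficients, with respect to the three generators, lie in $[0,1)$.

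If the heights of the generators are $(1,1,1)$, this follows from Pick's theorem. If they are $(1,1,0)$, take any nonzero lattice point in the half-open parallelepiped. Its height is less than $2$, and is nonzero because the third generator is primitive. If the heights are $(1,0,0)$, the cone is unimodular because $\Delta$ is Delzant.

Star subdivision at such a point replaces each cone containing it by cones of smaller multiplicity. It is realised by an arbitrarily small rational truncation of the epigraph, that is, by including one more affine function with integral gradient in the maximum. As in toric resolution of singularities, the process terminates.
\end{proof}

\begin{lemma}\label{lemem}
Let $P\subset\rl^n$ be a lattice polytope with a unimodular triangulation, and let $g$ be continuous and concave on $P$. Then
\[
\sum_{u\in kP\cap\itg^n}g(u/k)\le k^n\int_Pg\,dx+\frac{k^{n-1}}2\int_{\partial P}g\,d\sigma+o(k^{n-1}).
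\]
\end{lemma}

\begin{proof}
In suitable lattice coordinates, the $k$-th dilate of each simplex is $\{0\le x_1\le\dots\le x_n\le k\}$. Subdivide it by the hyperplanes $x_i\in\itg$ and $x_i-x_j\in\itg$. On each small simplex, the mean of a concave function is at least the mean of its values at the vertices. Summing gives $k^n\int_Pg\ge\sum_ua_ug(u/k)$, with bounded weights $a_u$.

The hyperplane arrangement is invariant under lattice translations and under $-\mathrm{id}$. So a dilated simplex contributes $1$ to $a_u$ at its interior points, and $1/2$ at the relative interior points of its facets. With $O(k^{n-2})$ exceptions, we therefore have $a_u=1$ in the interior of $kP$ and $a_u=1/2$ on its boundary. The lemma follows from the convergence of Riemann sums on $\partial P$.
\end{proof}

\end{document}
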